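\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\poly}{poly}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caC}{\mathcal{C}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\caP}{\mathcal{P}}
\newcommand{\caQ}{\mathcal{Q}}
\newcommand{\caR}{\mathcal{R}}
\newcommand{\Filter}{\mathrm{Filter}}
\newcommand{\Prune}{\mathrm{Prune}}
\newcommand{\Hubs}{\mathsf{Hubs}}
\newcommand{\Find}{\mathsf{Find}}
\newcommand{\inn}{\mathrm{in}}

\title{Exact Distance Sensitivity Oracles for Many Failures\\ with Subpolynomial Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

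\begin{document}
\maketitle

\begin{abstract}
An \emph{$f$-failure distance sensitivity oracle} ($f$-DSO) stores a weighted directed graph $G$ on $n$ vertices. Given two vertices and a set $F$ of at most $f$ failed vertices and edges, it returns their exact distance in $G-F$. We construct a deterministic $f$-DSO for arbitrary real weights, with polynomial preprocessing time and query time
\[2^{O\left(\sqrt{\log n\cdot\log(f\log n)}\right)}.\]
For every $f=n^{o(1)}$, the query time is $n^{o(1)}$ and the size is $n^{7+o(1)}$; the size drops to $n^{5+o(1)}$ if $G$ is undirected or acyclic. For every $\varepsilon>0$, the oracle handles $n^{\Omega(\varepsilon^2)}$ failures in $O(n^\varepsilon)$ time. Earlier exact oracles need size $n^{\Omega(f)}$, or query time at least linear in $n$, or query time exponential in $f$. Those of the last kind apply only to edge failures in undirected graphs [Duan and Ren, STOC'22; Dey and Gupta, STOC'24].

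The construction rests on a search tree that is shared by all vertex pairs. Each node stores paths of low congestion, so one failure affects only a small fraction of its pairs. As a result, the depth of the tree does not depend on $f$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G=(V,E)$ be a weighted directed graph with $n$ vertices. We wish to preprocess $G$ so that, given vertices $u,v$ and a set $F\subseteq V\cup E$ of at most $f$ failures, we can quickly compute the distance from $u$ to $v$ in $G-F$. We call a data structure for this task an \emph{$f$-failure distance sensitivity oracle}, or $f$-DSO.

In a large network, many components may be down at once, even though they form a tiny part of the whole. One would like the cost of rerouting to depend mildly on the number of failures, and hardly at all on the size of the network. Neither obvious solution achieves this. Dijkstra's algorithm may read the entire graph, and the table of all answers has $O(n^{f+2})$ entries for fixed $f$ (see \cite{HT26} for its construction).

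The case $f=1$ is well understood. Demetrescu et al.~\cite{DTCR08} obtained size $O(n^2\log n)$ and constant query time, and Bernstein and Karger \cite{BK09} gave a construction in $\tilde O(n|E|)$ time. For small positive integer weights, Ren \cite{Ren22} combined constant query time with subcubic preprocessing. The preprocessing was accelerated in \cite{GR21} and, for unweighted graphs, in \cite{KS23}. For $f=2$, Duan and Pettie \cite{DP09} obtained size $O(n^2\log^3n)$ and query time $O(\log n)$.

For larger $f$, the known oracles fall into two groups. Those in the first group apply to directed graphs, but spend at least linear time on a query. The oracle of Weimann and Yuster \cite{WY13} has query time $n^{2-\Theta(1/f)}$. For integer weights in $[-W,W]$, the algebraic oracle of van den Brand and Saranurak \cite{BS19} takes $Wn\cdot\poly(f,\log n)$ time; see also \cite{KS23} for unweighted graphs.

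The second group is restricted to edge failures in undirected graphs. Duan and Ren \cite{DR22} obtained size $O(fn^4)$ and query time $f^{O(f)}$. For polynomially bounded integer weights, Dey and Gupta \cite{DG24} obtained size $\tilde O(f^4n^2)$ and query time $(f\log n)^{O(f^2)}$. Both query bounds are worse than Dijkstra's algorithm already for $f=\log n$.

Recent oracles for undirected graphs handle polynomially many edge or vertex failures, at the price of a constant approximation factor \cite{HLRS26,Long26}. To our knowledge, no \emph{exact} oracle of polynomial size and query time $O(n^{0.99})$ was known for $\log n$ failures, even in unweighted undirected graphs.

\subsection{Our Results}

Our starting point is the following lemma.

\begin{lemma}[Informal]\label{lem:informal}
Let $f=n^{o(1)}$. From any polynomial-size family of paths we can select $n^{6+o(1)}$ paths with the following property. Given $F$, we can compute in $n^{o(1)}$ time a set of \emph{hubs}, such that every member of the family that is a shortest path of $G-F$ is selected or passes through a hub.
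\end{lemma}

The hubs depend on $F$ alone. Hence, if we cut a shortest path at all its hubs, the pieces need no further cutting. Applying the lemma $O(\log n)$ times gives our main result.

\begin{theorem}\label{thm:main}
Let $G$ be a directed graph with real edge weights and no negative cycle. For all integers $f,k\ge1$, there is an $f$-DSO for $G$ with
\[\text{size }\ f^{3k}\,n^7\,(\log n)^{O(k)}\qquad\text{and query time }\ f^{2k+1}\,n^{4/k}\,(\log n)^{O(k)}.\]
If $G$ is acyclic, or undirected with nonnegative weights, then $n^7$ can be replaced by $n^5$. The preprocessing and query algorithms are deterministic, and the preprocessing time is polynomial in the size bound.
\end{theorem}

For constant $k$, the query time is a polynomial in $f$ times an arbitrarily small power of $n$. Choosing $k=\lceil\sqrt{\log n/\log(f\log n)}\rceil$ balances the two factors.

\begin{corollary}\label{cor:main}
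For every $f$, we can construct in $n^{O(1)}$ time an $f$-DSO with query time
\[2^{O\left(\sqrt{\log n\cdot\log(f\log n)}\right)},\]
where the hidden constants are absolute. For $f=n^{o(1)}$, it has size $n^{7+o(1)}$ and query time $n^{o(1)}$. For $f=n^\delta$ with constant $\delta>0$, it has query time $n^{O(\sqrt\delta)}$.
\end{corollary}

The weakness of our oracle is its size. The oracles cited above remain preferable for $f\le2$, and for a constant number of edge failures in undirected graphs. The large exponent is caused only by paths with many edges. Call an oracle \emph{$h$-truncated} if it never underestimates the distance, and is exact whenever some shortest $u$--$v$ path of $G-F$ has at most $h$ edges.

\begin{theorem}\label{thm:truncated}
For every $2\le h<n$, there is an $h$-truncated $f$-DSO of size $f\,h^k\,n^2\,(\log n)^{O(k)}$, with the query time and the other guarantees of Theorem~\ref{thm:main}. In particular, if $f,h=n^{o(1)}$, we can achieve size $n^{2+o(1)}$ and query time $n^{o(1)}$.
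\end{theorem}

For arbitrary weights, the usual tool for this task is a replacement path covering \cite{WY13,BCCS26}, which uses a number of subgraphs exponential in $\min\{f,h\}$.

Several of our ingredients have precedents. Duan and Ren \cite{DR22} also look for a few vertices that hit the desired path, and the fault-tolerant trees of Chechik et al.~\cite{CCFK17} also branch on a failure that destroys a stored path. In both cases the depth of the search grows with $f$. Storing paths of low congestion and treating congested vertices separately is an idea from dynamic shortest paths \cite{ACK17,PW20}, and our exponential prices come from online routing \cite{AAP93}. We grow paths scale by scale as in \cite{Zwick02,Ren22}, and form candidates from stored subpaths in the spirit of \cite{DI04}. Our size bound adapts the counting of branching events in distance preservers \cite{CE06,Bod17}, and combines it with chaining over $\varepsilon$-nets \cite{HW87,Mat99}. The main new ingredient is a single tree for all vertex pairs, in which progress is measured by the number of remaining pairs.

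\subsection{Ties and Negative Weights}\label{sec:ties}

By reweighting with vertex potentials \cite{Joh77}, we may assume that all weights are nonnegative. The potentials are computed once for $G$, and they change the lengths of all $u$--$v$ paths by the same known amount.

Number the edges $1,\dots,|E|$. The \emph{key} of a walk is the triple consisting of its length, its number of edges, and the sum of $2^i$ over its edge numbers $i$. We write $P\preceq Q$ if the key of $P$ is lexicographically at most that of $Q$. Keys add under concatenation, and deleting a closed subwalk decreases the key. Distinct simple paths with the same first and last vertex have distinct keys.

Consequently, if $v$ is reachable from $u$ in $G-F$, there is a unique $u$--$v$ walk of minimum key in $G-F$, and it is a simple path. We denote it by $uv\diamond F$. Its subpath from $x$ to $y$ is $xy\diamond F$, since otherwise we could exchange this subpath for one of smaller key. The third coordinate of the key is used only during preprocessing.

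\subsection{Notation}

The graph is simple, and all paths are simple. We assume $n\ge4$ and $f\le n^2$, and write $L=\lceil\log_2n\rceil$. We work on a word RAM that can also add, subtract and compare edge weights in constant time.
\begin{itemize}
\item For a path $P$, we write $|P|$ for its number of edges and $\|P\|$ for its length. Its subpath from $x$ to $y$ is $P[x,y]$. Its vertices other than the two endpoints are \emph{inner}, and they form the set $\inn(P)$.
\item A path \emph{survives} $F$ if it is contained in $G-F$. A \emph{replacement path} is a path of the form $uv\diamond F$ with $|F|\le f$.
\item $V(F)$ consists of the failed vertices and the endpoints of the failed edges, so $|V(F)|\le 2f$.
\end{itemize}
If $|P|\ge2$, then every edge of $P$ has an endpoint in $\inn(P)$. Such a path therefore survives $F$ whenever its endpoints are not in $F$ and $\inn(P)\cap V(F)=\varnothing$.

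\section{Constructing an $f$-DSO with Subpolynomial Query Time}\label{sec:construction}

This section derives Theorems~\ref{thm:main} and~\ref{thm:truncated} from a formal version of Lemma~\ref{lem:informal}.

There are too many replacement paths to list, so we proceed in rounds, doubling the number of edges each time. The candidates in a round are the concatenations of two paths kept in the previous round. We first discard some candidates that provably are not replacement paths. Then we apply Lemma~\ref{lem:informal}, which keeps only a small subfamily. A shortest path of $G-F$ that avoids the hubs of every round is never lost. To answer a query, it then suffices to run Dijkstra's algorithm on a small graph whose vertices are the hubs and the two query vertices.

\subsection{Pruning the Candidates}\label{sec:prune}

Two replacement paths may separate and meet again, but they can do so only $O(f)$ times while travelling in the same direction.

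\begin{definition}
A \emph{ladder} of two paths $P,Q$ is a sequence of distinct vertices $z_1,\dots,z_s$ that appear in this order on both paths, such that $P[z_i,z_{i+1}]\ne Q[z_i,z_{i+1}]$ for all $i<s$. A family of paths is \emph{tame} if every ladder of two of its members has at most $g:=2f+1$ vertices. If $G$ is undirected, we also require a tame family to be closed under reversing paths.
\end{definition}

\begin{lemma}\label{lem:prune}
Given a family $\caC$ of paths, we can compute in $\poly(n,|\caC|)$ time a tame family $\Prune(\caC)$ that contains every replacement path in $\caC$. It consists of members of $\caC$ and, if $G$ is undirected, their reversals.
\end{lemma}
\begin{proof}
If $G$ is undirected, we first add all reversals. For two paths $P,Q$, a longest ladder can be found in polynomial time by dynamic programming over their common vertices.

Suppose that $P,Q$ have a ladder $z_1,\dots,z_{2f+2}$. On each of its $2f+1$ segments, one of the two paths has strictly larger key. Say that $P$ has the larger key on at least $f+1$ segments. We claim that $P$ is not a replacement path.

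Assume that $P=uv\diamond F$ with $|F|\le f$. No $z_i$ is in $F$, since these vertices lie on $P$. As $Q$ is simple, each failure then lies on at most one of the segments $Q[z_i,z_{i+1}]$. So some segment $Q[z_i,z_{i+1}]$ survives $F$ and has smaller key than $P[z_i,z_{i+1}]$. This contradicts $P[z_i,z_{i+1}]=z_iz_{i+1}\diamond F$.

We may thus delete $P$. In an undirected graph we also delete its reversal, which is not a replacement path either. We repeat until no such ladder remains.
\end{proof}

\subsection{The Filtering Lemma}\label{sec:filter}

We now state Lemma~\ref{lem:informal} formally. It comes in three variants, with the following bounds $S$ on the number of stored paths:
\begin{enumerate}[(a)]
\item $S=f^{3k}\,n^6\,(\log n)^{O(k)}$, for every graph;
\item $S=f^{3k}\,n^4\,(\log n)^{O(k)}$, if $G$ is acyclic or undirected;
\item $S=f\,h^{k-1}\,n^2\,(\log n)^{O(k)}$, for every graph, where $h$ bounds the number of edges of a path.
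\end{enumerate}

\begin{lemma}\label{lem:filter}
Let $k\ge1$ and $M\ge2$. Let $\caC$ be a tame family of at most $M$ paths, each with at least $2$ and at most $h$ edges. In each variant, we can deterministically build in $\poly(S,M)$ time a data structure $\Filter(\caC)$ of size $O(S\cdot(h+\log M))$. It stores at most $S$ paths of $\caC$ with their lengths, and supports the following operations for every $F$ with $|F|\le f$.
\begin{itemize}
\item $\Hubs(F)$ returns a set of vertices. Both its size and the running time are at most
\[f^k\,n^{2/k}\,(\log n)^{O(k)}\log M.\]
\item $\Find(x,y,F)$, for distinct $x,y\in V\setminus F$, takes $O(kf\log^2n)$ time. It returns either $\bot$ or a pointer to a stored $x$--$y$ path that survives $F$. If $xy\diamond F$ belongs to $\caC$ and has no inner vertex in $\Hubs(F)$, then it returns $xy\diamond F$.
\end{itemize}
\end{lemma}

Note that $S$ does not depend on $M$. Forming concatenations squares the number of paths, and the lemma brings this number back to $S$ in every round.

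\subsection{Doubling the Number of Edges}\label{sec:doubling}

Fix $2\le h<n$ and a variant, and let $t_\star=\lceil\log_2h\rceil$. Let $\caP_0$ be the set of all paths with one edge. For $t=1,\dots,t_\star$ we do the following.
\begin{enumerate}
\item Let $\caC_t$ be the set of all simple paths with at most $h$ edges that are concatenations of two members of $\caP_{t-1}$.
\item Build $\caD_t=\Filter(\Prune(\caC_t))$, and denote its operations by $\Hubs_t$ and $\Find_t$.
\item Let $\caP_t$ consist of $\caP_0$ and the paths stored in $\caD_t$.
\end{enumerate}
The oracle consists of $G$ and $\caD_1,\dots,\caD_{t_\star}$. For a failure set $F$, define
\[T(F)=\bigcup_{t=1}^{t_\star}\Hubs_t(F).\]

\begin{lemma}\label{lem:doubling}
Let $1\le t\le t_\star$ and $P=xy\diamond F$, where $|F|\le f$. If $2\le|P|\le\min\{2^t,h\}$ and $\inn(P)\cap T(F)=\varnothing$, then $\Find_t(x,y,F)$ returns $P$. In particular, $P\in\caP_t$.
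\end{lemma}
\begin{proof}
We use induction on $t$. Split $P$ into two subpaths with $\lfloor|P|/2\rfloor$ and $\lceil|P|/2\rceil$ edges. Each has the form $x'y'\diamond F$, has at most $2^{t-1}$ edges, and has no inner vertex in $T(F)$. A subpath with one edge lies in $\caP_0\subseteq\caP_{t-1}$. A longer one can occur only if $t\ge2$, and then it lies in $\caP_{t-1}$ by induction. Thus $P\in\caC_t$.

Since $P$ is a replacement path, Lemma~\ref{lem:prune} gives $P\in\Prune(\caC_t)$. It has no inner vertex in $\Hubs_t(F)$, so Lemma~\ref{lem:filter} applies.
\end{proof}

\subsection{Putting It Together}\label{sec:together}

Consider a query $(u,v,F)$ with $u,v\notin F$. We compute the set of \emph{terminals}
\[U=(T(F)\setminus F)\cup\{u,v\}\]
and build a directed graph $K$ on $U$. For distinct $x,y\in U$ there are up to two choices for the arc from $x$ to $y$. One is the edge $(x,y)$, if it exists in $G-F$. The other is the path returned by $\Find_{t_\star}(x,y,F)$, if there is one. We keep the shorter choice, preferring the edge in a tie, and give the arc its length. We return the distance from $u$ to $v$ in $K$.

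\paragraph{Correctness.}
Every arc of $K$ represents a path in $G-F$, so the answer is never too small. Suppose that $P=uv\diamond F$ exists and $|P|\le h$. Cut $P$ at all its terminals. Every piece has the form $xy\diamond F$ with $x,y\in U$. Its inner vertices are neither terminals nor failed, so they lie outside $T(F)$. The piece is either a surviving edge or, by Lemma~\ref{lem:doubling}, the path returned by $\Find_{t_\star}(x,y,F)$. Hence $K$ contains a $u$--$v$ path of length at most $\|P\|$. The oracle is therefore an $h$-truncated $f$-DSO.

\paragraph{Complexity.}
In every round we may take $M=2(S+n^2)^2$, so $\log M=O(k\log n)$. The preprocessing time is $\poly(S,n)$, and the size is $O(S\cdot(h+k\log n)\log n)$. The number of terminals, and the time to find them, is at most $f^kn^{2/k}(\log n)^{O(k)}$. Building $K$ and running Dijkstra's algorithm takes $O(|U|^2\cdot kf\log^2n)$ time. The query time is thus
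\[f^{2k+1}\,n^{4/k}\,(\log n)^{O(k)}.\]

Theorem~\ref{thm:main} follows from variants (a) and (b) with $h=n-1$. Theorem~\ref{thm:truncated} follows from variant (c); for its last sentence, take $k=\lceil\sqrt{\log n/\log(fh\log n)}\rceil$.

\section{Proof of Lemma~\ref{lem:filter}}\label{sec:proof}

We call the members of $\caC$ \emph{candidates}. A \emph{pair} is an ordered pair $(x,y)$ of distinct vertices, and its candidates are those that lead from $x$ to $y$.

\subsection{Selecting Paths with Low Congestion}

The next lemma chooses \emph{representatives} for a set of pairs. No vertex lies on many representatives, and a candidate can be better than the representatives of its pair only if it contains a hub.

\begin{lemma}\label{lem:select}
Let $A$ be a set of $m$ pairs, let $q\ge1$ be an integer, and let $0<\eta\le1$ be rational. In polynomial time we can compute a set $Z\subseteq V$ of hubs and, for each pair in $A$, a list of at most $q$ of its candidates (repetitions allowed), such that the following hold.
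\begin{enumerate}[(i)]
\item Each vertex is an inner vertex of at most $1+L/\eta$ entries, counted over all lists.
\item $|Z|\le1+(1+\eta qm)\ln M$.
\item If $P$ is a candidate of a pair in $A$ and $\inn(P)\cap Z=\varnothing$, then the list of this pair has exactly $q$ entries, and each entry $Q$ satisfies $Q\preceq P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give each vertex $z$ a price $p(z)$, initially $1/n$. A candidate is \emph{cheap} if the current prices of its inner vertices sum to at most $1$, and \emph{expensive} otherwise.

We make $q$ passes over $A$. When we reach a pair, we skip it if it has no cheap candidate. Otherwise we append its cheap candidate $Q$ of minimum key to its list, and multiply $p(z)$ by $1+\eta$ for every $z\in\inn(Q)$.

Suppose that $z$ is an inner vertex of $\ell\ge1$ entries. When the last of them was chosen, we had $(1+\eta)^{\ell-1}/n=p(z)\le1$. Since $1+\eta\ge2^\eta$, this gives (i).

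Each choice raises the total price by at most $\eta$. The final total price $\Pi$ thus satisfies $1\le\Pi\le1+\eta qm$. Let $\caH$ be any nonempty set of candidates that are expensive at the end. Then
\[\sum_{z\in V}p(z)\cdot\bigl|\{P\in\caH:z\in\inn(P)\}\bigr|>|\caH|,\]
so some vertex is an inner vertex of more than $|\caH|/\Pi$ members of $\caH$. Starting from all expensive candidates, we repeatedly add such a vertex to $Z$ and remove the candidates it hits. None remains after at most $1+\Pi\ln M$ steps, which gives (ii).

If $\inn(P)\cap Z=\varnothing$, then $P$ is cheap at the end. Prices never decrease, so $P$ was cheap throughout. In every pass, its pair therefore received an entry $Q\preceq P$. This gives (iii).
\end{proof}

\subsection{The Preprocessing Algorithm}

A failure at $z$ destroys only a small fraction of the representatives, and we will handle the affected pairs recursively. One recursive instance for every vertex $z$ would give a structure of size $n^{\Theta(k)}$. The following lemma, proved in Section~\ref{sec:blocks}, lets different vertices share their instances. Define $(d,\beta)$ according to the variant:
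\[\text{(a) } d=3,\ \beta=O(f^3\log^4n);\qquad
\text{(b) } d=2,\ \beta=O(f^2\log^3n);\qquad
\text{(c) } d=1,\ \beta=h.\]

\begin{lemma}\label{lem:blocks}
Let $\caQ\subseteq\caC$ with $|\caQ|\le n^2$, and write $\caQ_z=\{Q\in\caQ:z\in\inn(Q)\}$. In polynomial time we can compute a collection $\caB$ of nonempty subsets of $\caQ$, called \emph{blocks}, and a list $\caB(z)\subseteq\caB$ for every vertex $z$ with $\caQ_z\ne\varnothing$, such that the following hold.
\begin{enumerate}[(i)]
\item Every block is contained in $\caQ_y$ for some vertex $y$.
\item $\caB(z)$ has at most $2L+1$ blocks, and their union contains $\caQ_z$.
\item $\sum_{B\in\caB}|B|^d\le\beta\,|\caQ|^d$.
\end{enumerate}
\end{lemma}

Let $\lambda=\lceil n^{2/k}\rceil$ and $q_\star=2f(L+1)+1$. The structure $\Filter(\caC)$ is a rooted tree. Each node has a nonempty set of pairs, and the root has all pairs. A node with pair set $A$, where $|A|=m$, is processed as follows.

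\paragraph{Case I: $m\le2\lambda L$.}
The node is a leaf. We apply Lemma~\ref{lem:select} with $q=q_\star$ and $\eta=1$, and store the hubs and the representatives. Each vertex is an inner vertex of at most $L+1$ representatives, counted with multiplicity.

\paragraph{Case II: $m>2\lambda L$.}
The node is \emph{internal}. We apply Lemma~\ref{lem:select} with $q=1$ and $\eta=2\lambda L/m$, and store the hubs and the set $\caQ$ of representatives. Every vertex $z$ satisfies
\begin{equation}\label{eq:load}
|\caQ_z|\le1+\frac{m}{2\lambda}\le\frac m\lambda.
\end{equation}
We apply Lemma~\ref{lem:blocks} to $\caQ$. For each block $B$ we create a child, whose pairs are the endpoint pairs of the paths in $B$. We store each list $\caB(z)$ as a list of pointers to children. Every child is processed from scratch, with fresh prices and with the same family $\caC$.

\paragraph{Depth and number of hubs.}
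By \eqref{eq:load} and Lemma~\ref{lem:blocks}(i), a node at depth $j$ has at most $n^2/\lambda^j$ pairs. At depth $k-1$ this is at most $\lambda$, so the tree has depth at most $k-1$. In both cases $\eta qm=O(f\lambda L^2)$. By Lemma~\ref{lem:select}(ii), each node has
\begin{equation}\label{eq:hubs}
O(f\lambda L^2\log M)
\end{equation}
hubs.

\paragraph{Size.}
Let $m_\nu$ be the number of pairs of node $\nu$. By Lemma~\ref{lem:blocks}(iii), the sum of $m_\nu^d$ over the nodes at depth $j$ is at most $\beta^jn^{2d}$. The total number of representatives is therefore at most
\[q_\star\sum_\nu m_\nu\le q_\star\sum_\nu m_\nu^d\le q_\star\,k\,\beta^{k-1}n^{2d}=:S.\]
In each variant, this is the value of $S$ announced in Section~\ref{sec:filter}.

We store each representative as a vertex sequence, together with its length, its number of edges and a sorted array of its inner vertices. This takes $O(h)$ words. A node with $m$ pairs has $O(q_\star m\log M)$ hubs by Lemma~\ref{lem:select}(ii), and at most $mh$ lists $\caB(z)$, each of $O(L)$ words. The total size is $O(S\cdot(h+\log M))$. The pairs and the lists of a node are kept in sorted arrays, so each can be located in $O(\log n)$ time. There are at most $S$ nodes, and each is built in polynomial time.

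\subsection{The Query Algorithm}

Fix $F$ with $|F|\le f$. The root is \emph{active}. A child of an active node is active if it appears in that node's list $\caB(z)$ for some $z\in V(F)$.

\paragraph{Computing $\Hubs(F)$.}
We traverse the active nodes and return the union of their hub sets. An active node has at most $\Delta=2f(2L+1)$ active children, so there are at most $2\Delta^{k-1}$ active nodes. By \eqref{eq:hubs}, the output size and the running time are at most $f^kn^{2/k}(\log n)^{O(k)}\log M$.

\paragraph{Computing $\Find(x,y,F)$.}
We walk down from the root, always staying at an active node whose pair set contains $(x,y)$. At each node we do the following.
\begin{enumerate}
\item If $(x,y)$ has a representative $Q$ with $\inn(Q)\cap V(F)=\varnothing$, return $Q$.
\item Otherwise, if we are at a leaf or $(x,y)$ has no representative, return $\bot$.
\item Otherwise, let $Q$ be the unique representative of $(x,y)$, and choose $z\in\inn(Q)\cap V(F)$. By Lemma~\ref{lem:blocks}(ii), some child in $\caB(z)$ contains the pair $(x,y)$. This child is active, and we move to it.
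\end{enumerate}
Testing one representative takes $O(f\log n)$ time, and a pair has at most $q_\star$ of them in a node. To avoid testing all of them at a leaf, we store one more index there. For each pair and each inner vertex of one of its representatives, the index lists the at most $L+1$ representatives of the pair that have this inner vertex. This changes the size by a constant factor only. Step 1 at a leaf then marks the entries listed for the vertices of $V(F)$ and looks for an unmarked one, in $O(f\log n)$ time. Step 3 finds the child in $O(\log^2n)$ time. The total time is $O(kf\log^2n)$.

\paragraph{Correctness.}
A returned path has at least two edges, endpoints outside $F$, and no inner vertex in $V(F)$. It therefore survives $F$.

Now suppose that $P=xy\diamond F$ belongs to $\caC$ and has no inner vertex in $\Hubs(F)$. Every visited node is active, so Lemma~\ref{lem:select}(iii) applies to $P$ at each of them. In particular, $(x,y)$ has a representative at every internal node that we visit. If we reach a leaf, then $(x,y)$ has $q_\star$ representatives there, and at most $2f(L+1)<q_\star$ of them have an inner vertex in $V(F)$. Hence the algorithm never returns $\bot$.

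It thus returns a representative $Q$ that survives $F$ and satisfies $Q\preceq P$. Since $P$ is the unique surviving $x$--$y$ path of minimum key, we have $Q=P$. This proves Lemma~\ref{lem:filter}, assuming Lemma~\ref{lem:blocks}.

\subsection{Computing the Blocks}\label{sec:blocks}

This is the only place where we use tameness. For a set $\caR$ of paths, the \emph{pattern} of a vertex $z$ is $\caR_z=\{R\in\caR:z\in\inn(R)\}$. A pattern is \emph{maximal} if no other pattern properly contains it. Recall that ladders have at most $g=2f+1$ vertices.

We will use the Erd\H os--Szekeres theorem in this form: a sequence of distinct numbers with no monotone subsequence of length $g+1$ has length at most $g^2$.

\begin{lemma}\label{lem:patterns}
A set $\caR\subseteq\caC$ of $r\ge1$ paths has at most $3g^3r^3$ maximal patterns. If $G$ is acyclic or undirected, it has at most $3g^2r^2$ maximal patterns.
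\end{lemma}
\begin{proof}
Every candidate has an inner vertex, so maximal patterns are nonempty.

\emph{General graphs.} Let $P,Q\in\caR$, possibly equal. Call $z\in\inn(P)\cap\inn(Q)$ a \emph{merge vertex} of $(P,Q)$, unless its predecessors on $P$ and on $Q$ are the same vertex and this vertex lies in $\inn(P)\cap\inn(Q)$.

Every maximal pattern is the pattern of a merge vertex. Indeed, suppose that $\caR_z\ne\varnothing$ and $z$ is not a merge vertex. Then all paths of $\caR_z$ enter $z$ from one vertex $z'$, and $\caR_{z'}\supseteq\caR_z$. Repeating this step moves us backwards along a fixed path of $\caR_z$, so we eventually reach a merge vertex whose pattern contains $\caR_z$.

Fix $(P,Q)$. If two merge vertices $z,z'$ appear in this order on both paths, then $P[z,z']\ne Q[z,z']$, because $z'$ is a merge vertex. Hence any sequence of merge vertices in a common order is a ladder. Label each merge vertex with the length of the longest such sequence that ends in it. There are at most $g$ labels, and vertices with the same label appear in opposite orders on $P$ and $Q$.

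Fix a label, and let $z_1,\dots,z_s$ be its vertices in their order on $P$. For a path $R\in\caR$, the indices $i$ with $z_i\in\inn(R)$ form maximal runs of consecutive integers. We claim that there are at most $g^2$ runs.

Choose one vertex from each run. Any two chosen vertices are separated, both on $P$ and on $Q$, by some $z_j\notin\inn(R)$. The subpath of $R$ between the two chosen vertices contains only inner vertices of $R$, so it misses $z_j$. Thus a set of chosen vertices that $R$ visits in increasing order of index is a ladder of $R$ and $P$. A set that $R$ visits in decreasing order is a ladder of $R$ and $Q$. Either has at most $g$ vertices, and the claim follows from the Erd\H os--Szekeres theorem.

As $i$ increases, each $R$ therefore enters or leaves $\caR_{z_i}$ at most $2g^2$ times. The vertices of one label have at most $2g^2r+1$ different patterns. Summing over all labels and all $(P,Q)$ gives at most $r^2g(2g^2r+1)\le3g^3r^3$ patterns.

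\emph{Acyclic or undirected graphs.} Fix $P\in\caR$, and now let $z_1,\dots,z_s$ be all its inner vertices, in order. For $R\in\caR$, define the runs and choose one vertex from each as before. Chosen vertices that $R$ visits in increasing order form a ladder of $R$ and $P$. In an acyclic graph, $R$ cannot visit two of them in decreasing order. In an undirected graph, chosen vertices visited in decreasing order form a ladder of $R$ and the reversal of $P$, which also belongs to $\caC$. Again there are at most $g^2$ runs, so at most $2g^2r+1$ patterns occur on $\inn(P)$. Summing over $P$ gives at most $3g^2r^2$ nonempty patterns.
\end{proof}

We now approximate the sets $\caQ_z$ at geometrically finer scales. At a coarse scale, a few sets approximate all the others. The blocks will be the differences between consecutive approximations.

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
Let $m=|\caQ|$. If $m=0$, no blocks are needed. In variant (c), the blocks are the nonempty sets $\caQ_z$, and $\caB(z)=\{\caQ_z\}$. Their total size is at most $hm$, as required.

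Consider variant (a) or (b), and let $I=\lceil\log_2m\rceil\le2L$. For each $0\le i\le I$, we compute a nonempty set $\caR^i\subseteq\caQ$ that intersects every set of the form $\caQ_z\setminus\caQ_y$ having at least $m/2^i$ elements. There are at most $n^2$ such sets, and each contains at least a $2^{-i}$ fraction of $\caQ$. The greedy hitting set algorithm therefore gives $|\caR^i|=O(2^iL)$.

Let $N_i\subseteq V$ contain one vertex for each maximal pattern of $\caR^i$. By Lemma~\ref{lem:patterns},
\begin{equation}\label{eq:net}
|N_i|=O\bigl((gL2^i)^d\bigr).
\end{equation}
For every vertex $z$, choose $\pi_i(z)\in N_i$ whose pattern in $\caR^i$ contains that of $z$. Then $\caR^i$ does not intersect $\caQ_z\setminus\caQ_{\pi_i(z)}$, and hence
\begin{equation}\label{eq:error}
|\caQ_z\setminus\caQ_{\pi_i(z)}|<m/2^i.
\end{equation}

The blocks are the nonempty sets among
\[B_0(y)=\caQ_y\quad(y\in N_0),\qquad B_i(y)=\caQ_y\setminus\caQ_{\pi_{i-1}(y)}\quad(1\le i\le I,\ y\in N_i).\]
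Property (i) is immediate.

For (ii), let $y_I=\pi_I(z)$, and let $y_{i-1}=\pi_{i-1}(y_i)$ for $i=I,\dots,1$. The list $\caB(z)$ consists of the nonempty sets among $B_0(y_0),\dots,B_I(y_I)$. By \eqref{eq:error} with $i=I$, we have $\caQ_z\subseteq\caQ_{y_I}$. Given $Q\in\caQ_z$, let $i$ be the smallest index with $Q\in\caQ_{y_i}$. Then $Q\in B_i(y_i)$.

For (iii), note that $|B_i(y)|\le2m/2^i$. This is trivial for $i=0$, and follows from \eqref{eq:error} for $i\ge1$. By \eqref{eq:net},
\[\sum_{B\in\caB}|B|^d\le\sum_{i=0}^I|N_i|\left(\frac{2m}{2^i}\right)^d=O(g^dL^{d+1})\cdot m^d.\qedhere\]
\end{proof}

\section{Reporting Paths and Handling Other Changes}

\paragraph{Reporting a path.}
Each arc of the graph $K$ in Section~\ref{sec:together} is an edge of $G$ or points to an explicitly stored path. We run Dijkstra's algorithm on $K$ with ties broken by the total number of edges of $G$, and expand the arcs of the resulting path. The correctness argument shows that $K$ represents $uv\diamond F$. The expanded walk therefore has minimum length and, subject to that, the fewest edges, so it is a simple path. If it has $\ell$ edges, reporting it takes $O(\ell)$ additional time and no additional storage.

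\paragraph{Insertions and weight changes.}
For $h=n-1$, the argument of Section~\ref{sec:together} applies to any terminal set $U$ with $T(F)\setminus F\subseteq U\subseteq V\setminus F$. It shows that $K$ preserves all distances of $G-F$ between terminals.

Suppose that all weights are nonnegative, and that a query deletes, inserts or reweights at most $f$ edges. Let $F$ be the set of old edges that are deleted or reweighted. We add the endpoints of all changed edges to $U$, build $K$, and add the new and reweighted edges to it. A shortest path in the modified graph consists of such edges and of paths in $G-F$ between terminals. We thus obtain the exact distance within the bounds of Theorem~\ref{thm:main}.

\section{Open Questions}

The most pressing question is the size. Is there an $f$-DSO of size $n^{2+o(1)}$ and query time $n^{o(1)}$ for all $f=n^{o(1)}$? Theorem~\ref{thm:truncated} achieves this for paths with $n^{o(1)}$ edges. On longer paths, our tree pays for the many positions at which a failure can hit a representative.

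Second, can an oracle of polynomial size answer queries in $\poly(f,\log n)$ time? Our query visits roughly $f^k$ nodes with roughly $n^{2/k}$ hubs each, and no choice of $k$ makes both quantities that small.

Finally, our preprocessing time is a polynomial of large degree, which we did not try to optimize. For a single failure, preprocessing is known to be about as fast as all-pairs shortest paths in several settings \cite{BK09,KS23}. We do not know whether this is possible for many failures.

\end{document}
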